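\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Which polarization types are projectively normal?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Mathematics Classification Number: 14C20, 14K05, 14K25, 14N05.

\section{Introduction}

Consider a complex abelian variety $A$ of dimension $g$, polarized by a line
bundle $L$ of type $\delta=(d_1,\dots,d_g)$, and put $d=h^0(L)=d_1\cdots d_g$.
We ask for which $\delta$ a general such $L$ gives a projectively normal
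embedding. Counting quadrics shows that $d\geq 2^{g+1}-1$ is necessary.

Koizumi [K] proved projective normality for $d_1\geq3$, and Rubei [R] settled
the types with $d_1=2$. For arbitrary type, Iyer [I] showed that $d>2^gg!$
suffices when $A$ is simple, and suggested that better bounds should take the
structure of the type into account. For general $A$ the bound was lowered
to $(8g)^g/(2\,g!)$ by Hwang and To [HT], and then to $d>2^{2g-1}$ by Ito [It2].
Ito's bound is the best one valid for every type, because of the type
$(2,4,\dots,4)$. Fuentes Garc\'{\i}a [F] treated $g=3,4$ by computer, apart from
the types $(1,3,6)$ and $(1,3,3,6)$, and made two conjectures. One says that
$d\geq2^{g+1}-1$ suffices for the type $(1,\dots,1,d)$, and was proved by Ito
[It1]. The other says that the type $(1,3,\dots,3,6)$ is never projectively
normal. Obstructions for some types are given in [R], [F] and [AP].

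We give here an exact criterion. Let $s$ be the number of even $d_i$ and $t$ the
number of $d_i$ divisible by $4$. Put
$$e(\delta)=\begin{cases}-1&\text{if } s=0,\\ 0&\text{if } s=t>0,\\
2^{s+t}&\text{if } s>t.\end{cases}$$
Call $\delta$ {\em exceptional} if it is $(1,\dots,1,3,\dots,3)$ or
$(1,\dots,1,3,\dots,3,6)$, with at least one $1$ and at least one $3$. Call
$\delta$ {\em admissible} if it is not exceptional and
\begin{equation}\label{main}
d\ \geq\ 2^{g+1}+e(\delta).
\end{equation}

\begin{thm}\label{A}
1) If some $(A,L)$ of type $\delta$ is projectively normal, then $\delta$ is
admissible.

2) There are absolute constants $D$ and $g_0$ such that a general $(A,L)$ of
admissible type is projectively normal in each of the following cases:

(a) every $d_i>1$ is even;

(b) $d\geq 2^{g+2}$;

(c) $d_g>D$;

(d) $g>g_0$ and no $d_i$ equals $3$.
\end{thm}

So the question is answered, in all dimensions at once, for every type with
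$d_g>D$. It is also answered for all but finitely many of the types without an
entry $3$. Part 1) proves the remaining conjecture of Fuentes Garc\'{\i}a.
Case (b) replaces Ito's $4^g/2$ by $4\cdot2^g$, about twice the necessary bound,
with a complete list of exceptions:

\begin{cor}\label{B}
Suppose $h^0(L)\geq2^{g+2}$. A general $(A,L)$ of type $\delta$ is projectively
normal if and only if $\delta$ is neither exceptional, nor a type with $d_g\leq4$
and some $d_i=2$.
\end{cor}

We do not prove that every admissible type is projectively normal, and the
constants $D$ and $g_0$ are not effective. The types left open are described in
\ref{last}.

The proof goes as follows. By [I] and [F], projective normality means that
certain matrices of theta constants have independent columns. Counting their
rows up to sign gives (\ref{main}), and a theta identity excludes the exceptional
types (Section 2). For the converse we let the period matrix tend to infinity
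along a positive definite quadratic form; degenerations were used for very
ampleness in [DHS]. Each row then concentrates in its cheapest columns, and we
must share the rows equally among the columns. Simple rounding gives (a) and (b)
(Section 3).

For the exact bound we cannot afford rounding. We regard the sharing as a
transportation problem, in which ties between optimal solutions could make a
determinant cancel. Building the quadratic form one variable at a time, with
random coefficients, we keep the ties few. When $d$ is large compared with the
number of odd entries $d_i>1$, we remove them altogether (Section 4). In the other
cases $d$ is divisible by a high power of an odd number, and the subspace theorem
shows that (\ref{main}) holds with enough room to discard the tied rows
(Section 5).

\medskip
\noindent{\bf Notations:}
The odd entries of $\delta$ are $n_1\geq\dots\geq n_m$, so $m=g-s$. The first $k$
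of them are greater than $1$, and the other $r=m-k$ are equal to $1$. Every
$n_j$ divides every even entry. We write $\nu$ for the product of the numbers
$d_i/2$ with $d_i$ even, and
$$N=\nu n_1\cdots n_k=d/2^s,\qquad N_j=\nu n_1\cdots n_j/2^j .$$
The first Betti number of a graph $\Gamma$ is $b_1(\Gamma)$.

\section{`2-normality' and theta constants}

An ample line bundle on an abelian variety gives a projectively normal embedding
if and only if $\rho_2:Sym^2H^0(L)\to H^0(L^2)$ is surjective (see [I],
Proposition 2.3). This condition is open, and the moduli space of type $\delta$
is irreducible, so one example suffices for a general pair. In this section we
write $\rho_2$ in a convenient form and prove \ref{A} 1).

Fix $\gamma\in\{0,\frac12\}^s$. For $0\leq j\leq m$ put
$$X_j=(\gamma+\Z^s)\times\Z^j,\qquad
\Lambda_j=\prod_{d_i\ \rm even}\tfrac{d_i}2\Z\ \times\ n_1\Z\times\dots\times n_j\Z .$$
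Fix also a character $\chi:\Lambda_0\to\{\pm1\}$, and extend it to $\Lambda_j$
trivially on the last $j$ factors.

\begin{defn}
A {\em class} of level $j$ is a coset $\xi$ of $\Lambda_j$ in $X_j$, and a
{\em row} is a set $\xi\cup-\xi$. The row is {\em special} if $\xi=-\xi$, and
{\em ordinary} otherwise. A special row is {\em null} if $\chi(2x)=-1$ for
$x\in\xi$. The {\em column} of $x\in X_j$ is the element of $(\Z/2)^j$ given by
its last $j$ coordinates.
\end{defn}

On a special row $\chi(2x)$ does not depend on $x$. Since the $n_j$ are odd, each
class meets each column, and the special rows of the different levels correspond
to one another by projection. There are at most $2^t$ of them at each level.

For a complex quadratic form $Q$ on $\R^g$ with positive definite real part,
consider the matrix
$$M_{\gamma,\chi}(Q)=\Big(\sum_{x\in\xi,\ x\ {\rm in\ column}\ a}
\chi(x-x_\xi)\,e^{-Q(x)}\Big)_{\xi,\,a}.$$
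Here $\xi$ runs over the classes of level $m$, with base points $x_\xi\in\xi$,
and $a$ runs over $(\Z/2)^m$. The next statement refines [F], Theorem 2.2, which
is based on [I].

\begin{pro}\label{matrix}
Period matrices correspond bijectively to forms $Q$ as above, in such a way that
$\rho_2$ is surjective if and only if $M_{\gamma,\chi}(Q)$ has rank $2^m$ for all
$\gamma$ and $\chi$.
\end{pro}
\pf Write $A=\C^g/(\tau\Z^g+{\rm diag}(\delta)\Z^g)$ and
$H=\prod_i\frac1{d_i}\Z/\Z$. Up to a translation of $L$, the spaces $H^0(L)$ and
$H^0(L^2)$ have the bases (see [BL])
$$\theta_b=\sum_{v\in b+\Z^g}e^{\pi i\,v\tau v+2\pi i\,vz}\quad(b\in H),\qquad
\Theta_c=\sum_{v\in c+\Z^g}e^{2\pi i\,v\tau v+4\pi i\,vz}\quad(2c\in H).$$
Put $\vartheta(h)=\sum_{y\in h+\Z^g}e^{2\pi i\,y\tau y}$. For $2c\in H$ and
$h\in c+H$, multiplying the series gives
$$\theta_{c+h}\,\theta_{c-h}=\sum_{\ve\in\frac12\Z^g/\Z^g}
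\vartheta(h+\ve)\,\Theta_{c+\ve}.$$
Hence $\rho_2$ is surjective if and only if, for every $c$, the map
\begin{equation}\label{map}
\lambda\ \longmapsto\ \Big(\sum_\ve\lambda(\ve)\,\vartheta(h+\ve)\Big)_{h\in c+H}
\end{equation}
is injective on functions $\lambda:\frac12\Z^g/\Z^g\to\C$.

Only $c$ modulo $H+\frac12\Z^g$ matters. So we can take $c_i=0$ for $d_i$ odd,
and $c_i=\gamma_i/d_i$ with $\gamma_i\in\{0,\frac12\}$ for $d_i$ even. The map
(\ref{map}) commutes with translation by the $2$-torsion subgroup $(\Z/2)^s$ of
$H$, so it splits according to the characters $\chi$ of this subgroup.
Substitute $x_i=d_iy_i$ for $d_i$ even and $x_i=2d_iy_i$ for $d_i$ odd, and put
$Q(x)=-2\pi i\,y\tau y$. For $d_i$ odd, the residues of $x_i$ modulo $d_i$ and
modulo $2$ record $h_i$ and $\ve_i$. After reordering the coordinates, the
$\chi$-part of (\ref{map}) therefore has the matrix $M_{\gamma,\chi}(Q)$. \qed

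By the symmetry $x\mapsto-x$, the lines of $M_{\gamma,\chi}$ indexed by $\xi$ and
$-\xi$ agree up to sign, and a null row gives a zero line. So the rank is at most
the number of non-null rows of level $m$, which is
$$R=\frac{N+\sigma}2,\qquad\text{where }\ \sigma=\sum_{\xi=-\xi}\chi(2x_\xi).$$
The sum $\sigma$ is a product over the coordinates. An odd entry contributes
$1$. An entry $d_i\equiv2\pmod4$ contributes $1$ or $-1$, and an entry divisible
by $4$ contributes $2$ or $0$. All these values occur, independently, as $\gamma$
and $\chi$ vary. Thus $\sigma\in\{0,\pm2^t\}$, and its least value is
$-e(\delta)/2^s$. It follows that
\begin{equation}\label{count}
(\ref{main})\text{ holds}\iff R\geq2^m\ \text{ for all }\gamma,\chi .
\end{equation}

\noindent{\bf Proof of \ref{A} 1):}
By \ref{matrix} and (\ref{count}), the inequality (\ref{main}) is necessary.
Let $\delta$ be exceptional. We use the original order of the coordinates, so
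that $d_1=1$, and we find an element of the kernel of (\ref{map}).

Let $\omega(\alpha)=0,1,-1$ for $\alpha\equiv0,1,2\pmod3$. If $d_g=3$, put $c=0$
and $\phi(\alpha)=\alpha\,\omega(\alpha)$. If $d_g=6$, put
$c=(0,\dots,0,\frac14)$ and $\phi=\omega$. In both cases $2c\in H$. Define
$$\lambda(\ve)=\sum_{y\in c+\ve+\Z^g}\phi(2y_1)\,e^{2\pi i\,y\tau y/3}.$$
For $\ve=(\frac12,0,\dots,0)$, the exponential belonging to $y=c+\ve$ has total
coefficient $2$ or $1$. So $\lambda\neq0$ for a dense set of $\tau$.

Let $h=c+h'$, with $h'\in H$ and $3h'=0$. Then
$\sum_\ve\lambda(\ve)\vartheta(h+\ve)$ is a sum over the pairs $(x,y)$ with
$y\in c+\frac12\Z^g$ and $x-y\in h'+\Z^g$. With $u=x+y$, $v=x-y$, $w=-2x$, it
becomes
$$\sum\phi(u_1-v_1)\,e^{\pi i(u\tau u+v\tau v+w\tau w)/3},$$
summed over $v\in h'+\Z^g$ and $u,w\in h'+2c+\Z^g$ with $u+v+w=0$. The first
coordinates $u_1,v_1,w_1$ are integers with sum zero. So the three numbers
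$u_1-v_1$, $v_1-w_1$, $w_1-u_1$ are congruent modulo $3$, and they add up to zero.

If $d_g=3$, averaging over the cyclic permutations of $(u,v,w)$ shows that the
sum vanishes. If $d_g=6$, exchanging $u$ and $w$ changes the sign of each term, so
the sum vanishes again. In this case the other elements of $c+H$ have the form
$h+2c$. The substitution $y\mapsto-y$ gives $\lambda(\ve+2c)=-\lambda(\ve)$, so
the sum vanishes for them too.

Thus (\ref{map}) has rank less than $2^g$ for a dense set of $\tau$, and by
continuity for every $\tau$. \qed

\section{Degeneration of the matrices}

From now on $\delta$ is admissible, and $\gamma,\chi$ are fixed. We say that $M$
{\em has full rank} if $M_{\gamma,\chi}(Q)$ has rank $2^m$ for some $Q$. It then
has this rank on a dense open set of forms. So we can treat each pair
$(\gamma,\chi)$ separately.

\begin{defn}
A {\em weight} of level $j$ is a pair $(Q,f)$, where $Q$ is a real positive
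definite form on $\R^{s+j}$ and $f$ is a real function on the columns, which we
also view as a function on $X_j$. A point of $X_j$ is {\em minimal} if it
minimizes $Q+f$ on its class. A row {\em touches} the columns of its minimal
points. It {\em belongs} to the column $a$ if its only minimal points are
$\pm x$, for some $x$ in the column $a$.
\end{defn}

We call $Q$ {\em generic} if its coefficients are linearly independent over $\Q$.
Then $Q(x)=Q(x')$ implies $x'=\pm x$ on $X_j$. So a row has at most one pair
$\pm x$ of minimal points in each column, and a row which touches only one column
belongs to it.

We pass from level $j$ to level $j+1$ as follows. Write the points of $X_{j+1}$
as $(x,z)$, and the two columns above $a$ as $a0$ and $a1$. Given $(Q,f)$, a real
linear form $l$ on $\R^{s+j}$ and a function $f'$ on the columns of level $j+1$,
consider the weight
\begin{equation}\label{ext}
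\big(\,Q(x)+\kappa\,(z-l(x))^2,\ \ f+\kappa f'\,\big)
\end{equation}
for small $\kappa>0$. The values of $Q+f$ are discrete, and the perturbation is
bounded below. So the minimal points of a class are those of its points $(x,z)$,
with $x$ minimal, at which the {\em cost}
$$(z-l(x))^2+f'(x,z)$$
is least.

\begin{lemma}\label{round}
Take a weight of level $j<m$, and let $n=n_{j+1}=2w+1$. For each column $a$, let
$Y_a=-Y_a$ be a set of minimal points whose rows belong to $a$. If $n>1$, assume
that the non-zero points of $Y_a$ lie in ordinary rows. Let $q_a$ be an integer
with $0\leq q_a\leq|Y_a|/2$.

Then there is a weight of level $j+1$ whose minimal points above $x\in Y_a$ are
the $(x,z)$ with $-w\leq z\leq w$, except for $q_a$ non-zero pairs $\pm x$. Above
such a pair they are the $\pm(x,z)$ with $-w+1\leq z\leq w+1$. The row of each of
these points belongs to the column of the point.
\end{lemma}
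\pf Choose $l$ so that $|l|$ takes distinct values in $(0,\frac12)$ on the
non-zero pairs, and choose signs so that $l(x)\geq0$. Take
$0<\theta_a<\frac12$. Above $a$, put $f'=-n(1-2\theta_a)$ if
$z\equiv w+1\pmod2$, and $f'=0$ otherwise. Replacing $z=-w$ by $w+1$ changes the
cost by $2n(\theta_a-l(x))$. Any other replacement of a $z\in[-w,w]$ by an integer
congruent to it modulo $n$ raises the cost. Now choose $\theta_a$ so that exactly
$q_a$ pairs have $l(x)>\theta_a$. \qed

\begin{pro}\label{full}
Suppose that, for a weight of some level $j\geq k$, at least $2^{m-j}$ non-null
rows belong to each column. Then $M$ has full rank.
\end{pro}
\pf If $j<m$, then $n_{j+1}=1$, and \ref{round} divides $2^{m-j}$ rows belonging
to $a$ equally between $a0$ and $a1$. So we may assume $j=m$. For each column
choose a class in a non-null row belonging to it, and consider the corresponding
square submatrix of $M_{\gamma,\chi}(TQ)$, for $T>0$. Multiply the column $a$ by
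$e^{-Tf(a)}$ and the line $\xi$ by $e^{T\min_\xi(Q+f)}$. As $T\to\infty$, the
result tends to a diagonal matrix with diagonal entries $\pm1$ or $\pm2$. \qed

\noindent{\bf Proof of \ref{A} 2), (a) and (b):}
In case (a) we have $k=0$. At level $0$ there is only one column, and for generic
$Q$ all $R$ non-null rows belong to it. Apply (\ref{count}) and \ref{full}.

In case (b) we may now assume $k\geq1$. We may also assume $r\geq1$, since
otherwise $d_1\geq3$ and Koizumi's theorem applies. At level $0$ take a generic
$Q$, and let $Y$ consist of the minimal points of the ordinary rows, together
with $0$ if $\gamma=0$. Apply \ref{round} repeatedly, each time to the points
produced by the previous step. A set $Y_a$ with $\beta$ points gives two sets, with
$$(w+1)\beta-2q_a\quad\text{and}\quad w\beta+2q_a$$
points. We choose $q_a$ so that both numbers are at least $n\beta/2-1$, and both
equal $n\beta/2$ if $4$ divides $\beta$.

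Let $\beta_j$ be the least size of the sets at level $j$, and let
$\zeta=2/(n_k-2)$. Then
$$\beta_{j+1}-\zeta\ \geq\ \tfrac12n_{j+1}(\beta_j-\zeta)\qquad(j<k).$$
It is enough to find one $j\leq k$ with $\beta_j-\zeta\geq N_j/2$. Indeed, then
$\beta_k\geq N_k/2=d/2^{s+k+1}\geq2^{r+1}$, so at least $2^r$ non-null rows belong
to each column of level $k$, and \ref{full} applies.

Suppose $s\geq1$, and take $j=0$. Write $\nu=2^tu$, so that $n_k^s$ divides $u$.
Since $\beta_0\geq\nu-2^t$, it suffices that $2^t(u/2-1)\geq\zeta$. This holds
unless $n_k=u=3$. In that case $s=1$, and $d_g$ is $6$ or $12$. If $d_g=6$, the
type is exceptional. If $d_g=12$, then $\nu=6$ and $\beta_0\geq5$, which is enough.

Suppose $s=0$. Then $\beta_1=(n_1-1)/2$, and $j=1$ works if
$n_1/4-1/2\geq\zeta$. This holds unless $n_k=3$ and $n_1\in\{3,9\}$. If $n_1=3$,
the type is exceptional. If $n_1=9$, then $k\geq2$, and the two sets of level $1$
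have $4$ and $5$ points. So $\beta_2\geq2n_2$, and
$\beta_2-2\geq9n_2/8=N_2/2$. \qed

\noindent{\bf Proof of \ref{B}:}
If $d\geq2^{g+2}$ and (\ref{main}) fails, then $s>t$ and $d<2^{s+t+1}$. As
$2^{s+t}$ divides $d$, we get $d=2^{s+t}$. This means that $d_g\leq4$ and some
$d_i=2$. Conversely, (\ref{main}) fails for all such types. Now use \ref{A} 1)
and 2)(b). \qed

\section{Balanced weights}

We now share out the rows without rounding. We use duality, strict
complementarity and the integrality of network flows from linear programming
(see [S]).

The {\em mass} of a row of level $j$ is the number of non-null rows of level $m$
above it, divided by $n_{j+1}\cdots n_m$. An ordinary row has mass $1$, and a
special row has mass at most $1$. For $j\geq k$, null rows have mass $0$ and all
other rows have mass $1$. Let $2^jp_j$ be the total mass at level $j$. Then
$$p_j=\frac RN\,N_j,\qquad p_{j+1}=\tfrac12n_{j+1}\,p_j,$$
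and by (\ref{count}) we have $p_j=R/2^j\geq2^{m-j}$ for $j\geq k$.

A {\em plan} distributes the mass of each row among the columns, so that every
column receives $p_j$. Let $Q$ be generic. The price of sending a unit of mass
from a row to a column is the minimum of $Q$ on their intersection. The plans of
least total price form a polytope $P(Q)$.

\begin{defn}
A weight $(Q,f)$ is {\em balanced} if $Q$ is generic and, in some plan, each row
sends mass only to columns which it touches. The {\em tie graph} $\Gamma$ has the
columns as vertices, and has one edge between $a\neq b$ for each row touching
both. Its largest degree is denoted by $\Delta$.
\end{defn}

By duality, every generic $Q$ is part of a balanced weight, and the plans in the
definition are then exactly those of $P(Q)$. Two of them differ by a real cycle in
the bipartite graph which joins each row to the columns it touches. The graph
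$\Gamma$ arises from that graph by replacing stars by complete graphs. Hence
\begin{equation}\label{dim}
\dim P(Q)\leq b_1(\Gamma).
\end{equation}

\begin{lemma}\label{two}
Take a balanced weight of level $j$. If $x,x'$ are minimal points of one class in
different columns, then $x-x'$ is primitive in $\Lambda_j$. Two columns are
joined by at most two edges. In particular $\Delta<2^{j+1}$ and
$b_1(\Gamma)\leq4^j$.
\end{lemma}
\pf Write $x-x'=qv$, with $v\in\Lambda_j$ primitive and $q\geq1$. The points
$x\pm2v$ have the same class and column as $x$. Therefore
$|\langle x,v\rangle|\leq Q(v)$, for the scalar product defined by $Q$. The same
holds for $x'$, so $q\leq2$. Since the columns differ, $q=1$.

Suppose $x$ is in column $a$ and $x'$ in column $b$. Then
$Q(x)-Q(x')=f(b)-f(a)$. As $Q$ is generic, this number determines the non-zero
element
$$x^2-x'^2=(x-x')(x+x')\in Sym^2\Q^{s+j}.$$
By unique factorization there are, up to sign, at most two possibilities for the
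primitive vector $x-x'$. Each of them determines $\pm x$, and so the row. \qed

\begin{lemma}\label{crit}
Take a balanced weight of level $j\geq k$. Then $M$ has full rank if either

(i) $p_j\geq2^{m-j}+\Delta$, or

(ii) $P(Q)$ is a single point.
\end{lemma}
\pf (i) Each column is touched by at least $p_j$ non-null rows, and all but at
most $\Delta$ of them belong to it. Apply \ref{full}.

(ii) By strict complementarity, we can choose $f$ so that in the optimal plan each
non-null row sends positive mass to every column it touches. The bipartite graph
of these pairs is a forest, since moving mass around a cycle would give another
optimal plan. By integrality of flows, we can assign each non-null row to one
adjacent column so that every column gets at least $2^{m-j}$ rows.

Working outwards from a root of each tree, we find a function on the columns
which, for every row, is smaller at the assigned column than at the other
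adjacent ones. Add a small positive multiple of it to $f$. Each non-null row then
belongs to its assigned column, and \ref{full} applies. \qed

Let $(Q,f)$ be balanced of level $1\leq j<m$, and let $l$ be a linear form whose
coefficients, together with $1$, are linearly independent over $\Q$. Consider the
plans of level $j+1$ which only use pairs (row, column) lying above touching
pairs. Such plans exist: spread a plan of $P(Q)$ proportionally over the rows
above, and equally over $a0$ and $a1$. Among them minimize the total price, where
a pair now has as price the least value of $(z-l(x))^2$ at its points with $x$
minimal.

By duality there is a function $f'$ such that an optimal plan sends mass only to
points of least cost. So (\ref{ext}) is balanced for this $f'$, provided that
$\kappa$ is small and transcendental over the field generated by the coefficients
of $Q$ and $l$. We denote its form by $Q_l$ and its tie graph by $\Gamma_l$.

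An edge of $\Gamma_l$ either joins some $a0$ to $a1$, or lies above an edge of
$\Gamma$. Put $p=p_j$, $n=n_{j+1}$, $\eta=p^{-0.44}$ and
$\varphi_a=f'(a1)-f'(a0)$. We call the column $a$ {\em good} if

(G1) $|\varphi_a|\leq\eta$;

(G2) at most one edge joins $a0$ to $a1$;

(G3) at most one edge lies above each edge at $a$.

\noindent The main result of this section is that most columns are good.

\begin{pro}\label{step}
Suppose that $p$ exceeds a suitable absolute constant, and that
\begin{equation}\label{hyp}
n\leq p^{0.01},\qquad \Delta\leq p^{0.01},\qquad 2^t\leq p^{0.4}.
\end{equation}
Choose the coefficients of $l$ independently and uniformly in $[0,4]$. Then each
column is good outside an event of probability at most $p^{-0.01}$.
\end{pro}
\pf {\em Step 1: the bound on $\varphi_a$.}
Let $Y$ contain one minimal point from each ordinary row belonging to $a$. At most
$\Delta+2^t\leq2p^{0.4}$ other rows touch $a$, so $p-2p^{0.4}\leq|Y|\leq p$. Let
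$E$ be the discrepancy of the points $l(x)$, $x\in Y$, on $\R/2\Z$. This is the
largest difference between the proportion of the points in an arc and the
normalized length of the arc. The Erd\H{o}s--Tur\'an inequality ([KN], Chapter 2,
Theorem 2.5) gives, with an absolute constant $C$,
$$E\leq C\Big(\frac1{|Y|}+\sum_{q=1}^{|Y|}\frac1{q|Y|}
\Big|\sum_{x\in Y}e^{\pi i\,q\,l(x)}\Big|\Big).$$
The terms of each inner sum are orthonormal functions of $l$. So $E$ has mean
$O(p^{-1/2}\log p)$, and $E\leq\eta/4n$ outside an event of probability
$O(p^{-0.05}\log p)$.

Assume $E\leq\eta/4n$ and $\varphi_a>\eta$. Let $x\in Y$, write $n=2w+1$, and let
$z_0$ be the integer nearest to $l(x)$. The $n$ rows above the row of $x$ are
represented by the $(x,z)$ with $|z-z_0|\leq w$. Those with $z$ even do not touch
$a1$. The number of odd $z$ is $w+1$ if $z_0+w$ is odd, and $w$ otherwise. In the
first case, the $z$ farthest from $l(x)$ is odd, and replacing it by the nearer of
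the even numbers $z\pm n$ changes the cost by
$$n(1-2|l(x)-z_0|)-\varphi_a.$$
Hence at most $w$ of these rows touch $a1$, unless $l(x)$ lies in a fixed arc of
normalized length $\frac12-\frac\eta{2n}$, where the bound is $w+1$. So $a1$
receives mass at most
$$|Y|\Big(\frac n2-\frac\eta{4n}\Big)+2np^{0.4}
\ \leq\ \frac{np}2-\frac{p^{0.55}}4+2p^{0.41}\ <\ \frac{np}2=p_{j+1}.$$
This is a contradiction. In the same way $\varphi_a<-\eta$ is impossible. Thus,
outside an event of probability $O(p^{-0.04}\log p)$, (G1) holds for $a$ and all
its neighbours.

A minimal point $(x,z)$ above one of these columns then satisfies
$|z-l(x)|\leq\frac n2+\frac\eta{2n}$, by comparison with $z\pm n$. So two such
points with the same $x$ have last coordinates differing by at most $n$.

{\em Step 2: avoiding coincidences.}
For each edge at $a$, fix minimal points $x,x'$ of one class representing it, with
$x$ in column $a$, and form the vectors $y=\alpha x-\alpha'x'$ with integers
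$|\alpha|,|\alpha'|\leq n$. For each special row touching $a$ at $x$, form the
vectors $y=\alpha x$ with $|\alpha|\leq n$. This gives at most
$9n^2\cdot2p^{0.4}\leq18p^{0.42}$ vectors. If $y\neq0$, then $2l(y)$ is uniformly
distributed modulo $1$. So, outside an event of probability at most $72p^{-0.02}$,
\begin{equation}\label{far}
{\rm dist}(2l(y),\Z)>2\eta\quad\text{for all these }y\neq0.
\end{equation}
The events excluded so far have total probability at most $p^{-0.01}$. We now
deduce (G2) and (G3).

{\em Step 3: (G2).}
An edge joining $a0$ to $a1$ gives minimal points $(x,z)$ and $(x,z+\alpha)$ of
one row, with $\alpha$ odd and $0<\alpha\leq n$. Their costs are equal, so
$$\alpha(2z+\alpha)-2l(\alpha x)=\pm\varphi_a .$$
If the row of $x$ is special, this is impossible, by (\ref{far}) if $x\neq0$, and
because the left side is odd if $x=0$. So the row is ordinary. Then $\alpha=n$ and
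$2n\,l(x)\equiv\mp\varphi_a$ modulo $1$. By the linear independence of $1$ and the
coefficients of $l$, this determines $\pm x$. The last paragraph of Step 1 then
determines $z$.

{\em Step 4: (G3).}
Take an edge at $a$, with its points $x,x'$. An edge above it is given by minimal
points $(x,z)$ and $(x',z')$ of one row. If the row of $x$ is ordinary, then
$z\equiv z'\pmod n$. Let a second such edge be given by $(x,z+\alpha)$ and
$(x',z'+\alpha')$, where $|\alpha|,|\alpha'|\leq n$. Subtracting the two
equalities of costs, we get
$$\big|\alpha(2z+\alpha)-\alpha'(2z'+\alpha')-2l(\alpha x-\alpha'x')\big|\leq2\eta<1.$$
By (\ref{far}),
$$\alpha x=\alpha'x'\qquad\text{and}\qquad\alpha(2z+\alpha)=\alpha'(2z'+\alpha').$$
In particular $\alpha\equiv\alpha'\pmod2$.

Suppose the row is ordinary. Then $\alpha\equiv\alpha'\pmod{2n}$, so
$\alpha'=\pm\alpha$. As $x'\neq\pm x$, we get $\alpha=\alpha'=0$.

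Suppose the row is special, and $(\alpha,\alpha')\neq(0,0)$. By \ref{two}, the
proportional vectors $x-x'$ and $x+x'$ are both primitive in $\Lambda_j$. So they
agree up to sign, and one of $x,x'$ is zero, say $x=0$. Then $\alpha'=0$ and
$z+\alpha=\pm z$, so the points are the same up to sign.

In all cases the two edges coincide. \qed

We note two consequences of the definition of a good column. First, by (G2), (G3)
and \ref{two},
\begin{equation}\label{deg}
\deg a0,\ \deg a1\ \leq\ \begin{cases}\deg a+1&\text{if $a$ is good},\\
4\deg a+2&\text{in any case}.\end{cases}
\end{equation}
Secondly,
\begin{equation}\label{betti}
b_1(\Gamma_l)\leq b_1(\Gamma)\quad\text{if all columns are good}.
\end{equation}
To see this, identify each $a0$ with $a1$, contracting the edge between them if
there is one. This does not lower $b_1$, and the result is a subgraph of $\Gamma$.

The entries of $\delta$ equal to $1$ can be used to shrink $P(Q)$. The idea of
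shrinking an optimal face by successive weights which do not cancel around a cycle
is taken from the theory of perfect matchings (see [FGT]).

\begin{lemma}\label{kill}
In the situation of \ref{step}, suppose also that $n=1$, $2^j\leq p^{1/300}$ and
$\dim P(Q)>0$. Then $\dim P(Q_l)<\dim P(Q)$ for some $l$.
\end{lemma}
\pf The plans in the relative interior of $P(Q)$ have a common support, and this
support contains a cycle. The cycle gives minimal points $x_1,\dots,x_{2q}$, with
$q\leq2^j$, which are distinct up to sign. Cyclically consecutive points share
alternately a row and a column. Put
$$\psi(u)={\rm dist}(u,\Z)^2=\frac1{12}+\sum_{h\neq0}\frac{(-1)^h}{2\pi^2h^2}\,e^{2\pi ihu},
\qquad F(l)=\sum_{i=1}^{2q}(-1)^i\psi(l(x_i)).$$
Let $x$ be a shortest non-zero vector among the $x_i$. The Fourier coefficient of
$F$ at $e^{2\pi i\,l(x)}$ is $\pm1/2\pi^2$. So $|F|$ has mean at least $1/20$.
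Since $|F|\leq2^j$, we have $|F|>1/40$ with probability at least $2^{-j}/40$. For
large $p$ this exceeds $2^jp^{-0.01}$. By \ref{step}, there is an $l$ with
$|F(l)|>1/40$ for which all columns are good.

As $n=1$, the rows of the two levels correspond bijectively. Adding the masses
sent to $a0$ and $a1$ gives an affine map $P(Q_l)\to P(Q)$. It is injective: by
(G2) at most one row can divide its contribution between $a0$ and $a1$, and the
division is fixed by the total which $a0$ receives.

Suppose the two dimensions are equal. Then the image meets the relative interior
of $P(Q)$, so there is a minimal point above each $x_i$. Let $a_i$ be the column
of $x_i$. By (G1), the least cost in the row above $x_i$ differs from
$\psi(l(x_i))+f'(a_i0)$ by at most $\eta$. In the alternating sum around the
cycle, the least costs cancel, and so do the terms $f'(a_i0)$. Hence
$|F(l)|\leq2q\eta<1/40$, a contradiction. \qed

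\section{Projective normality of $L$}

We need the following consequence of the subspace theorem ([E], Corollary 1). Fix
a finite set $S$ of primes, a number $0<\epsilon<1$ and a length $\ell$. Then there
are only finitely many tuples of integers $(y_1,\dots,y_\ell)$ with greatest common
divisor $1$, with sum zero and no vanishing proper subsum, such that the product
of the prime-to-$S$ parts of the $|y_i|$ is at most $(\max|y_i|)^{1-\epsilon}$.

\begin{lemma}\label{gap}
Fix an odd $n\geq3$ and a number $C\geq n$. The following holds for all
sufficiently large $q$. If $N\leq C^q$ is a positive multiple of $n^q$, if
$|\sigma|$ is zero or a power of $2$, and if $m\geq0$, then
$$|N+\sigma-2^{m+1}|\geq n^{0.95q}.$$
\end{lemma}
\pf Suppose $N+\sigma-2^{m+1}-y=0$, with $|y|<n^{0.95q}$. Take a smallest
vanishing subsum containing $N$. It has no vanishing proper subsum. As $N>|y|$, one
of its terms is a power of $2$ up to sign, so the greatest common divisor $G$ of
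its terms is a power of $2$. Divide by $G$, and let $S$ be the set of primes
dividing $2n$. The product of the prime-to-$S$ parts is at most
$$(N/G)\,n^{-0.05q}\leq(N/G)^{1-\epsilon},\qquad\text{where }\
\epsilon=\frac{0.05\log n}{\log C}.$$
So $N/G$ takes only finitely many values. Since $n^q$ divides it, $q$ is bounded.
\qed

We have $p_k-2^r=(N+\sigma-2^{m+1})/2^{k+1}$, and this is non-negative by
(\ref{count}). So whenever \ref{gap} applies with $n=n_k$, it gives
\begin{equation}\label{room}
p_k-2^r\ \geq\ n_k^{0.95q}/2^{k+1}.
\end{equation}

\noindent{\bf Proof of \ref{A} 2), (c):}
By (a) we may assume $k\geq1$. Put $j_0=\min(k,200)$ and $B=4^{200}$. We take $D$
large enough for the inequalities below; all the conditions imposed on it are
absolute.

Since $|\sigma|\leq2^t\leq N/3$, we have $p_j\geq N_j/4$. Also $\nu n_1\geq d_g$.
Hence
\begin{equation}\label{large}
p_j\geq\frac{d_g}{12}\Big(\frac32\Big)^j\quad\text{and}\quad p_j\geq\frac\nu4
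\qquad(1\leq j\leq k).
\end{equation}
For $k\leq j\leq\min(m,k+B)$ we have $p_j\geq p_k/2^B$. So all these $p_j$ are
large.

The first and third conditions of (\ref{hyp}) hold at all levels $j<m$ with
$j_0\leq j\leq k+B$. Indeed, an entry divisible by $4$ is at least $12$, so
$\nu\geq6^t$ and $2^t\leq\nu^{0.39}\leq p_j^{0.4}$. If $j\geq k$, then
$n_{j+1}=1$. If $j_0\leq j<k$, then $j\geq200$ and
$(n_{j+1}/2)^j\leq N_j\leq4p_j$, so $n_{j+1}\leq p_j^{0.01}$.

Start with any balanced weight of level $j_0$. We distinguish two cases.

\smallskip
{\em Case 1: $p_k\geq2^{400k}$.}
As the $n_j$ decrease, $\log p_j$ is a concave function of $j$. Since
$p_0\geq\frac14$, we get $p_j\geq2^{400j}/4$ for $j\leq k$. The $p_j$ being large,
it follows that
$$2^j\leq p_j^{1/300}\qquad\text{for }j_0\leq j\leq\min(m,k+B).$$
By \ref{two}, the second condition of (\ref{hyp}) then holds for every balanced
weight at these levels. Moreover $2^jp_j^{-0.01}<1$. So by \ref{step} we can go
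from level $j_0$ to level $k$ with all columns good at each step. By \ref{two},
(\ref{betti}) and (\ref{dim}), we reach level $k$ with $\dim P(Q)\leq B$.

If $p_k\geq2^r+2^{k+1}$, then $M$ has full rank by \ref{two} and \ref{crit} (i).
Otherwise $2^r>p_k/2$, and so $r\geq B$. After at most $B$ applications of
\ref{kill}, the polytope is a point, and $M$ has full rank by \ref{crit} (ii).

\smallskip
{\em Case 2: $p_k<2^{400k}$.}
Now $D<d_g\leq N\leq2^{k+2}p_k\leq2^{403k}$. So $k$ is large, $j_0=200$, and
$n_k\leq2^{403}$. As $n_k^k$ divides $N$, Lemma \ref{gap} applies with $q=k$ and
$C=2^{403}$, for each of the finitely many possible $n_k$. By (\ref{room}),
$$p_k-2^r\geq3^{0.95k}/2^{k+1}\geq(1.4)^k/2 .$$

It remains to make $\Delta$ smaller than this. For a balanced weight of level $j$,
put
$$\Phi_j=\sum_a(\deg a+1000)^{300}.$$
By \ref{two}, $\Phi_{200}$ is at most an absolute constant $C_1$. We construct
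balanced weights with $\Phi_j\leq3^jC_1$, for $200\leq j\leq k$.

Suppose this is done at level $j<k$. Then $\Delta\leq(3^jC_1)^{1/300}$. By
(\ref{large}), and since $3<(3/2)^3$, this is at most $p_j^{0.01}$. So \ref{step}
applies. By (\ref{deg}), $\Phi_{j+1}$ is bounded by a random variable whose mean
is at most
$$2\big(1.001^{300}+4^{300}p_j^{-0.01}\big)\Phi_j<3\Phi_j .$$
A suitable $l$ therefore completes the induction.

At level $k$ we obtain $\Delta\leq(3^kC_1)^{1/300}\leq(1.4)^k/2$, because $k$ is
large. So $M$ has full rank by \ref{crit} (i).

\smallskip
This holds for every $\gamma$ and $\chi$, and \ref{matrix} concludes the proof.
\qed

\noindent{\bf Proof of \ref{A} 2), (d):}
By (a) and (c) we may assume $k\geq1$ and $d_g\leq D$. Then $5\leq n_k\leq D$. Put
$q=k+s$. The number $N$ is divisible by $n_k^q$, and $N\leq d\leq D^q$. Since
$d\geq2^{g+1}-1$, the integer $q$ is large when $g$ is large. So \ref{gap} applies.
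As $5^{0.95}>4$, the bound (\ref{room}) gives $p_k-2^r\geq2^{k+1}$. Now apply
\ref{two} and \ref{crit} (i) to any balanced weight of level $k$. \qed

\begin{remark}\label{last}
For $g=3,4$, the types for which Fuentes Garc\'{\i}a [F] established generic
projective normality are exactly the admissible ones. So \ref{A} 1) completes the
classification in these dimensions.

We expect every admissible type to be generically projectively normal. By
\ref{A}, a counterexample must satisfy $d_g\leq D$ and
$2^{g+1}-1\leq d<2^{g+2}$, and all but finitely many counterexamples must have an
entry $3$. For those types, the bound $\Delta<2^{j+1}$ of \ref{two} can exceed
$p_j$, which may grow only like $(3/2)^j$, and the first $p_j$ are too small for
\ref{step}. Any argument for them has to distinguish a type such as
$(1,\dots,1,3,\dots,3,9)$ from the two exceptional families.
\end{remark}

\begin{thebibliography}{DHS}

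\bibitem[AP]{AP} Alvarado, N., Pareschi, G.: {\em Semihomogenous vector bundles,
$\Q$-twisted sheaves, duality, and linear systems on abelian varieties},
arXiv:2407.20646.

\bibitem[BL]{BL} Birkenhake, Ch., Lange, H.: {\em Complex abelian varieties},
2nd ed., Springer-Verlag, Berlin, (2004).

\bibitem[DHS]{DHS} Debarre, O., Hulek, K., Spandaw, J.: {\em Very ample linear
systems on abelian varieties}, Math. Ann. {\bf 300}, 181--202, (1994).

\bibitem[E]{E} Evertse, J.-H.: {\em On sums of $S$-units and linear recurrences},
Compositio Math. {\bf 53}, 225--244, (1984).

\bibitem[FGT]{FGT} Fenner, S., Gurjar, R., Thierauf, T.: {\em Bipartite perfect
matching is in quasi-NC}, Proceedings of STOC 2016, 754--763.

\bibitem[F]{F} Fuentes Garc\'{\i}a, L.: {\em Some results about the projective
normality of abelian varieties}, Arch. Math. {\bf 85}, (2005);
arXiv:math/0406262.

\bibitem[HT]{HT} Hwang, J.-M., To, W.-K.: {\em Buser-Sarnak invariant and
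projective normality of abelian varieties}, in Complex and differential geometry,
Springer, (2011); arXiv:1003.0742.

\bibitem[It1]{It1} Ito, A.: {\em Higher syzygies on general polarized abelian
varieties of type $(1,\dots,1,d)$}, Math. Nachr., (2023); arXiv:2011.09687.

\bibitem[It2]{It2} Ito, A.: {\em Projective normality and basepoint-freeness
thresholds of general polarized abelian varieties}, Bull. London Math. Soc.,
(2023); arXiv:2204.10035.

\bibitem[I]{I} Iyer, J.N.: {\em Projective normality of abelian varieties},
Trans. Amer. Math. Soc. {\bf 355}, 3209--3216, (2003); arXiv:math/0101067.

\bibitem[K]{K} Koizumi, S.: {\em Theta relations and projective normality of
abelian varieties}, Amer. J. Math. {\bf 98}, 865--889, (1976).

\bibitem[KN]{KN} Kuipers, L., Niederreiter, H.: {\em Uniform distribution of
sequences}, Wiley, New York, (1974).

\bibitem[R]{R} Rubei, E.: {\em Projective normality of abelian varieties with a
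line bundle of type $(2,\dots)$}, Boll. Unione Mat. Ital. B {\bf 1}, 361--367,
(1998).

\bibitem[S]{S} Schrijver, A.: {\em Theory of linear and integer programming},
Wiley, Chichester, (1986).

\end{thebibliography}

\end{document}
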